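# Palais–Smale sequences for harmonic maps and the geodesic flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how a Palais–Smale sequence for the Dirichlet energy of maps from a closed surface into a closed manifold can lose energy. Once the bubbles are removed, what remains is an invariant measure of the geodesic flow of the target, and every such measure that is symmetric under reversal occurs. Under a bound on the approximate Morse index, the measures that occur are exactly those carried by geodesics without conjugate points. Hence the energy identity holds for all Palais–Smale sequences of bounded index if and only if every complete geodesic of the target has conjugate points. This answers a question of Malizia.

The main analytic ingredient is a weak-$L^2$ form of the energy convexity of Colding–Minicozzi, valid for almost critical maps. We prove it by the Hardy inequality method of Lin–Sun–Zhou.

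## 0. Introduction

Let $\Sigma$ be a closed Riemann surface and $N\subset\mathbf R^L$ a closed connected Riemannian manifold. A map $u:\Sigma\to N$ is *harmonic* if it is a critical point of $E(u)=\frac12\int|\nabla u|^2$, that is, if its tension field $\tau(u)$ vanishes. Variational methods first produce only a *Palais–Smale sequence*, along which the energy is bounded and the tension tends to zero weakly. Since $E$ is conformally invariant, such a sequence need not converge, and one wants to know where its energy goes.

For the critical Sobolev exponent and for surfaces of constant mean curvature, Struwe [St] and Brezis–Coron [BC] showed that all the lost energy goes into finitely many bubbles. For harmonic maps, bubbling was discovered by Sacks–Uhlenbeck [SU]. The corresponding *energy identity* was proved for sequences of harmonic maps by Jost [J] and Parker [P]. It also holds when the tension is bounded in $L^2$ (Qing [Q], Ding–Tian [DT]) or in $L^p$ with $p>1$ (see [LS, WWZ]). For general Palais–Smale sequences, Bethuel [B] proved that the weak limit is harmonic; see also [FMS]. However, Parker [P, Section 4] showed that the energy identity fails, and to our knowledge the lost energy has not been described. Recently Malizia [M] asked whether a bound on a suitable approximate Morse index, in the spirit of Lions [L] and Fang–Ghoussoub [FG], restores the bubble decomposition.

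In this paper we describe the lost energy for every target, and we determine exactly when an index bound rules it out.

Our method comes from min-max theory. Colding–Minicozzi [CM] compared a map of small energy on a disk with its *harmonic replacement*, the minimizer with the same boundary values, by means of an energy convexity inequality. Lin–Sun–Zhou [LSZ] extended this inequality to free boundaries. They observed that a harmonic map of small energy has gradient at most a small multiple of the reciprocal distance to the boundary, so that Hardy's inequality absorbs the error terms. We apply their observation to almost critical maps. Such a map need not be close to its replacement in energy. We show that it is always close in a slightly weaker norm, and that the difference is one-dimensional.

We now state the results. For bounded $\varphi\in W^{1,2}(\Sigma,\mathbf R^L)$ put
$$\|\varphi\|=\|\varphi\|_{L^\infty}+\|\nabla\varphi\|_{L^2}.$$
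A map $u\in W^{1,2}(\Sigma,N)$ is *$\delta$-critical* if $|\langle\tau(u),\varphi\rangle|\le\delta\|\varphi\|$ for all such $\varphi$. A *Palais–Smale sequence* is a sequence of $\delta_k$-critical maps of bounded energy with $\delta_k\to0$. This includes the cases $\tau(u_k)\to0$ in $H^{-1}$ and $\tau(u_k)\to0$ in $L^1$.

We record the energy of $u$ as a measure $\mathbf m(u)$ on the unit tangent bundle $SN$. Extending $\Phi\in C^0(SN)$ to be positively homogeneous of degree two on each tangent space, we set
$$\int\Phi\,d\mathbf m(u)=\int_\Sigma\frac1{2\pi}\int_{|e|=1}\Phi(du_z(e))\,de\,dz .$$
This measure is conformally invariant and has mass $E(u)$. Let $\mathcal I$ be the set of finite nonnegative measures on $SN$ that are invariant under the geodesic flow $g^t$ and under $V\mapsto-V$.

**Theorem 0.1.** *Every Palais–Smale sequence has a subsequence $u_k$ converging weakly to a smooth harmonic map $u_\infty$, for which there are finitely many (possibly no) nonconstant harmonic maps $\omega_i:\mathbf S^2\to N$ and a measure $\nu\in\mathcal I$ with*
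$$\mathbf m(u_k)\rightharpoonup\mathbf m(u_\infty)+\sum_i\mathbf m(\omega_i)+\nu .\tag{0.1}$$
*The $\omega_i$ are weak limits of rescalings of $u_k$, and*
$$E(u_k)\to E(u_\infty)+\sum_iE(\omega_i)+\nu(SN),\qquad \operatorname{Area}(u_k)\to\operatorname{Area}(u_\infty)+\sum_i\operatorname{Area}(\omega_i).$$
*Conversely, every $\nu\in\mathcal I$ arises in this way from a sequence of smooth maps whose tension tends to zero in both $L^1$ and $H^{-1}$.*

We call $\nu$ the *defect*. For a bounded $W^{1,2}$ vector field $X$ along $u$, the second variation is
$$Q_u(X)=\int|D^uX|^2-\sum_{i=1}^2\langle \mathrm{Rm}(X,\partial_iu)\partial_iu,X\rangle ,$$
where $D^u$ is the covariant derivative. Let $\operatorname{ind}_c(u)$ be the supremum of the dimensions of spaces on which $Q_u(X)\le-c\|X\|^2$. A sequence has *index at most $I$* if $\limsup_k\operatorname{ind}_c(u_k)\le I$ for every $c>0$.

Let $\mathcal G\subset SN$ be the compact invariant set of vectors whose geodesic $\gamma:\mathbf R\to N$ has no pair of conjugate points.

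**Theorem 0.2.** *The defect of a Palais–Smale sequence of bounded index is supported in $\mathcal G$. Conversely, every $\nu\in\mathcal I$ supported in $\mathcal G$ is the defect of a Palais–Smale sequence of index zero.*

*In particular, the energy identity holds for all Palais–Smale sequences of bounded index if and only if every complete geodesic of $N$ has conjugate points.*

**Remark 0.3.**

1. If $N$ has positive Ricci curvature, then $\mathcal G$ is empty by Myers' theorem, and the answer to Malizia's question is positive. If $\pi_1(N)$ is infinite, then the universal cover contains a line, and the answer is negative.
2. An approximate index bound defined with the $W^{1,2}$-norm implies ours. So the first assertion of Theorem 0.2 applies to that notion too.
3. The defect need not sit on necks between bubbles. The examples in Section 6 have no bubbles at all.

Geodesics are known to appear as limits of necks for exact solutions of related problems, such as $\alpha$-harmonic maps and harmonic maps from degenerating surfaces; see Chen–Tian [CT] and Li–Wang [LW]. For such solutions, Li–Liu–Wang [LLW] derived the energy identity from an index bound and positive Ricci curvature. These arguments study the equation on finitely many long cylinders. For a Palais–Smale sequence, no finite family of cylinders need carry the lost energy.

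### Sketch of main ideas

Let $u$ be a $\delta$-critical map of small energy on a disk, and let $v$ be its harmonic replacement. In the equation for $u-v$, every term containing $\nabla v$ is controlled by the gradient estimate and Hardy's inequality, as in [LSZ]. The remaining term has an antisymmetric potential, which we treat in the Uhlenbeck–Rivière gauge [R]. This gives $\|\nabla(u-v)\|_{L^{2,\infty}}\le C\delta$. It also shows that, in a suitable frame, $\nabla(u-v)$ is almost the gradient of the potential of a measure of mass $O(\delta)$. The use of $L^{2,\infty}$ in energy quantization goes back to Lin–Rivière [LR].

The second ingredient is a fact about the plane: the potential of a small vector measure is close in energy to a map that factors through a tree. Comparing the position at a point of the tree with the position at an ancestor produces an almost parallel vector field $T$, which points along the motion of $u$. We insert functions of $T$ into the first and second variations. The first gives invariance under the geodesic flow, and the second excludes conjugate points.

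### Layout of the paper

Section 1 fixes notation, and Section 2 proves the convexity estimate. Section 3 states the local results and deduces the direct assertions of both theorems. The local results are proved in Sections 4 and 5, and the converse assertions in Section 6. Section 7 contains two standard lemmas.

## 1. Notations

- $D$ is the unit disk, $D_r(z)$ is the disk of radius $r$ about $z$, and $d(z)=1-|z|$.
- $\|\cdot\|_p$ and $\|\cdot\|_{2,\infty}$ are the $L^p$ and weak-$L^2$ norms, and $\nabla^\perp=(-\partial_2,\partial_1)$.
- $G(a,b)=\frac1{2\pi}\log\left|\frac{1-\bar ab}{a-b}\right|$ is the Green function of $D$.
- Constants $C$ depend only on $N\subset\mathbf R^L$ and on test functions that have been fixed.

Let $\Pi(y)$ be the orthogonal projection onto $T_yN$, extended to a smooth compactly supported field of symmetric matrices on $\mathbf R^L$. The matrix
$$\Gamma(y)[V]=\Pi(y)\,\partial_V\Pi(y)-\partial_V\Pi(y)\,\Pi(y)$$
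is antisymmetric. Along $N$ we have $\Pi\,d\Pi\,\Pi=0$. It follows that, for any $\mathbf R^L$-valued $Z$,
$$D^u(\Pi(u)Z)=\Pi(u)\big(\nabla Z+\Gamma(u)[\nabla u]Z\big),\qquad \tau(u)=\Delta u+\Gamma(u)[\nabla u]\cdot\nabla u.\tag{1.1}$$
Equivalently, $\langle\tau(u),\varphi\rangle=-\int\nabla u\cdot\nabla(\Pi(u)\varphi)$.

On $D$, we define $\delta$-criticality and the index using test fields with zero trace. Both notions are conformally invariant, and the corresponding bounds pass to subdomains.

A *harmonic replacement* of $u\in W^{1,2}(D,N)$ is a minimizer of $E$ among maps with the same trace. It exists by the direct method and is smooth in $D$ by Morrey's theorem.

## 2. Energy convexity for almost critical maps

We first recall the estimate that we are going to extend. Its free boundary version is in [LSZ].

**Theorem 2.1** ([CM, Theorem 3.1]). *If $v:D\to N$ is weakly harmonic with sufficiently small energy and $u\in W^{1,2}(D,N)$ has the same trace, then $\frac14\|\nabla(u-v)\|_2^2\le E(u)-E(v)$.*

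For a $\delta$-critical map $u$, neither side need be small with $\delta$. The following statement takes the place of Theorem 2.1.

**Theorem 2.2.** *There is $\varepsilon_0>0$ with the following property. Let $u:D\to N$ be $\delta$-critical with $E(u)\le\varepsilon_0$. Let $v$ be a harmonic replacement of $u$, and put $w=u-v$. Then*
$$\|\nabla w\|_{2,\infty}\le C\delta .\tag{2.1}$$
*Moreover, there are $P\in W^{1,2}(D,SO(L))$ and $\psi\in W_0^{1,2}(D,\mathbf R^L)$ such that $\Delta\psi$ is a measure and*
$$\|\nabla P+\Gamma(u)[\nabla w]P\|_2+\|\nabla w-P\nabla\psi\|_2+|\Delta\psi|(D)\le C\delta.\tag{2.2}$$

For $\delta=0$ we recover the uniqueness of weakly harmonic maps of small energy.

The proof uses the two tools of [LSZ]. The first is Hardy's inequality, $\|\varphi/d\|_2\le2\|\nabla\varphi\|_2$ for $\varphi\in W^{1,2}_0(D)$. The second is the estimate of [SU] for a harmonic map of small energy:
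$$\sup_{D_\rho(z)}|\nabla v|\le C\rho^{-1}\|\nabla v\|_{L^2(D_{2\rho}(z))}\qquad\text{if }D_{2\rho}(z)\subset D.\tag{2.3}$$
Together they give
$$\int_D|\varphi|^2|\nabla v|^2\le C\varepsilon_0\|\nabla\varphi\|_2^2\qquad\text{for }\varphi\in W_0^{1,2}(D).\tag{2.4}$$
We need a refinement involving only the weak norm of $\nabla w$.

**Lemma 2.3.** *Let $b=\|\nabla w\|_{2,\infty}$. Then, for all $\varphi\in W^{1,2}_0(D)$,*
$$\int_D|w|^2|\nabla v|^2\le C\varepsilon_0b^2,\qquad \int_D\big(|\nabla v||\nabla w|+|w||\nabla v|^2\big)|\varphi|\le C\sqrt{\varepsilon_0}\,b\,\|\nabla\varphi\|_2 .$$

*Proof.* Cover $D$ by Whitney disks $B_j=D_{\rho_j}(z_j)$, with $\rho_j=d(z_j)/4$, whose doubles have bounded overlap. Put $e_j=\|\nabla v\|_{L^2(2B_j)}$. Then $\sum e_j^2\le C\varepsilon_0$, and $|\nabla v|\le Ce_j/\rho_j$ on $B_j$ by (2.3).

Extend $w$ by zero. We have $\|\nabla w\|_{L^{3/2}(8B_j)}\le C\rho_j^{1/3}b$. Since $w$ vanishes on a fixed fraction of $8B_j$, the Sobolev–Poincaré inequality gives $\|w\|_{L^2(B_j)}\le C\rho_jb$. The first estimate follows by summation.

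For the second, Hölder's and Sobolev's inequalities bound the integral over $B_j$ by
$$C\,\frac{e_j}{\rho_j}\,\rho_j^{1/3}b\,\|\varphi\|_{L^3(B_j)}\le Cb\,e_j\big(\|\nabla\varphi\|_{L^2(B_j)}+\|\varphi/d\|_{L^2(B_j)}\big).$$
Now sum over $j$ and apply the Cauchy–Schwarz and Hardy inequalities. ∎

**Lemma 2.4** ([R, Lemma A.3]). *If $\Omega\in L^2(D,so(L)\otimes\mathbf R^2)$ has sufficiently small norm, then there are $P\in W^{1,2}(D,SO(L))$ and $\xi\in W^{1,2}_0(D,so(L))$ with*
$$\nabla^\perp\xi=P^{-1}\nabla P+P^{-1}\Omega P,\qquad\|\nabla P\|_2+\|\nabla\xi\|_2\le C\|\Omega\|_2 .\tag{2.5}$$

*Proof of Theorem 2.2.* The number $b$ is finite, because $\|\nabla w\|_2\le C\sqrt{\varepsilon_0}$. Put $\Omega=\Gamma(u)[\nabla w]$. Subtracting the equation for $v$ from (1.1) gives
$$\Delta w+\Omega\cdot\nabla w=\tau(u)-R,$$
where
$$R=\Gamma(u)[\nabla v]\cdot\nabla w+\Gamma(u)[\nabla w]\cdot\nabla v+(\Gamma(u)-\Gamma(v))[\nabla v]\cdot\nabla v .$$
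Thus $|R|\le C(|\nabla v||\nabla w|+|w||\nabla v|^2)$. With $P$ and $\xi$ from Lemma 2.4, the equation becomes
$$\operatorname{div}(P^{-1}\nabla w)=P^{-1}(\tau(u)-R)-\nabla^\perp\xi\cdot P^{-1}\nabla w .\tag{2.6}$$

*Step 1: the gauge.* Pair (2.5) with $\nabla^\perp\xi$. This expresses $\|\nabla\xi\|_2^2$ as a finite sum of terms
$$\int c\,dp\wedge d\xi_{ij}=-\int p\,dc\wedge d\xi_{ij}.$$
Here $p$ is an entry of $P$ or of $w$, and $c$ is a smooth function of $(P,u)$, so that $\|\nabla c\|_2\le C\sqrt{\varepsilon_0}$. By (2.5), $\|\nabla P\|_{2,\infty}\le C(b+\|\nabla\xi\|_2)$. Lemma 7.1 therefore gives $\|\nabla\xi\|_2\le C\sqrt{\varepsilon_0}(b+\|\nabla\xi\|_2)$. For small $\varepsilon_0$ we conclude that
$$\|\nabla\xi\|_2\le C\sqrt{\varepsilon_0}\,b.\tag{2.7}$$

*Step 2: the Hodge decomposition.* Decompose orthogonally
$$P^{-1}\nabla w=\nabla\alpha+\nabla^\perp\beta,\qquad\alpha\in W^{1,2}_0(D,\mathbf R^L).$$
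Since $w$ has zero trace, $\|\nabla\beta\|_2^2=\int P^{-1}\nabla w\cdot\nabla^\perp\beta$ is a sum of terms $\pm\int w_i\,dP_{ij}\wedge d\beta_j$. By Lemma 7.1,
$$\|\nabla\beta\|_2\le C\sqrt{\varepsilon_0}\,b.\tag{2.8}$$
Next test (2.6) with $\varphi\in C_c^\infty(D,\mathbf R^L)$. Using $\|P\varphi\|\le C\|\varphi\|$, Lemma 2.3 and (2.7), we get
$$\Big|\int\nabla\alpha\cdot\nabla\varphi\Big|\le C(\delta+\sqrt{\varepsilon_0}\,b)\|\varphi\| .$$
Lemma 7.2 then provides $\psi\in W_0^{1,2}$ with
$$|\Delta\psi|(D)+\|\nabla\psi\|_{2,\infty}+\|\nabla(\alpha-\psi)\|_2\le C(\delta+\sqrt{\varepsilon_0}\,b).\tag{2.9}$$

*Step 3: absorption.* By (2.8) and (2.9), $b\le C(\delta+\sqrt{\varepsilon_0}\,b)$. For small $\varepsilon_0$ this is (2.1). Inserting (2.1) into (2.7)–(2.9) gives (2.2). ∎

## 3. Overview of the blow-up analysis

In this section we reduce the direct assertions of Theorems 0.1 and 0.2 to a local result. Its proof rests on the following description of the difference between an almost critical map and its replacement.

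**Theorem 3.1.** *Let $u,v$ be as in Theorem 2.2, with $0<\delta\le1$. Then there are a function $s\in W_0^{1,2}(D)$ with $\|\nabla s\|_2\le C$, and a tangent field $T\in W^{1,2}_0$ along $u$ with $|T|\le1$, such that*
$$\int_D|\nabla u-\nabla v-T\otimes\nabla s|^2+|D^uT|^2+(1-|T|)^2|\nabla s|^2+\big(|T|^2+|u-v|^2\big)|\nabla v|^2\le C\delta .$$

The proof is in Section 4. Write $\mathbf m_\zeta$ and $\operatorname{Area}_\zeta$ for $\mathbf m$ and $\operatorname{Area}$ computed with a weight $\zeta^2$ on the domain.

**Theorem 3.2.** *Let $u_k:D\to N$ be a Palais–Smale sequence with $E(u_k)\le\varepsilon_0$ and weak limit $u_\infty$, and let $\zeta\in C_c^\infty(D)$. Then $u_\infty$ is smooth and harmonic. Along a subsequence,*
$$\mathbf m_\zeta(u_k)\rightharpoonup\mathbf m_\zeta(u_\infty)+\nu_\zeta,\qquad \operatorname{Area}_\zeta(u_k)\to\operatorname{Area}_\zeta(u_\infty),$$
*where $\nu_\zeta\in\mathcal I$. If the sequence has bounded index, then $\nu_\zeta$ is supported in $\mathcal G$.*

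The proof is in Section 5. Concentrations of energy at least $\varepsilon_0$ are handled by cutting them off.

**Lemma 3.3.** *Let $u_k$ be a Palais–Smale sequence on $\Sigma$ whose energy densities converge to a measure with an atom of mass $a$ at $p$. Then there are Palais–Smale sequences $u_k'$ on $\Sigma$ and $u_k''$ on $\mathbf S^2=\mathbf C\cup\{\infty\}$, and radii $r_k\to0$, with the following properties in a conformal chart centered at $p$.*

1. *$u_k'=u_k$ outside $D_{r_k}(0)$, and $u_k''=u_k$ inside $D_{r_k}(0)$.*
2. *The energies of $u_k'$ and $u_k''$ on the remaining disks tend to zero, and $E(u_k'')\to a$.*
3. *If $u_k$ has index at most $I$, then so do $u_k'$ and $u_k''$.*

*Proof.* By a diagonal argument, choose $r_k\to0$ and $\Lambda_k\to\infty$ with $\Lambda_kr_k\to0$, such that the energy on $\{r_k/\Lambda_k<|z|<\Lambda_kr_k\}$ tends to zero and the energy on $D_{r_k}(0)$ tends to $a$. By Fubini's theorem we may also arrange that $\int_{|z|=r_k}|\partial_\theta u_k|^2d\theta\to0$.

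The loop $u_k|_{|z|=r_k}$ then has small diameter. Coning it off to one of its points and projecting to $N$ fills it with energy $o(1)$. Using this filling on either side of the circle defines $u_k'$ and $u_k''$.

Let $\chi_k$ be the logarithmic cutoff equal to $0$ on $D_{r_k}(0)$ and to $1$ outside $D_{\Lambda_kr_k}(0)$, so that $\|\nabla\chi_k\|_2\to0$. The map $u_k'$ has energy $o(1)$ where $\chi_k\ne1$. Hence, uniformly in $\varphi$ and $X$,
$$\langle\tau(u_k'),\varphi\rangle=\langle\tau(u_k),\chi_k\varphi\rangle+o(1)\|\varphi\|,\qquad Q_{u_k}(\chi_kX)\le Q_{u_k'}(X)+o(1)\|X\|^2 .$$
Also $\|\chi_k\varphi\|\le2\|\varphi\|$ for large $k$. The first relation shows that $u_k'$ is a Palais–Smale sequence. The second shows that $\operatorname{ind}_c(u_k')\le\operatorname{ind}_{c/8}(u_k)$ for large $k$. The argument for $u_k''$ is the same, with a cutoff on the inner half of the annulus. ∎

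*Proof of the direct assertions of Theorems 0.1 and 0.2.* We pass to subsequences freely. Suppose first that the limit of the energy densities has no atom of mass at least $\varepsilon_0$. Cover the surface by finitely many conformal disks on which the energy is eventually below $\varepsilon_0$, and choose a subordinate partition of unity $\sum\zeta_j^2=1$. Theorem 3.2 gives all the conclusions, with no bubbles and with $\nu=\sum\nu_{\zeta_j}$.

Next consider sequences on $\mathbf S^2$. For the moment we allow reparametrization and count a nonconstant weak limit among the $\omega_i$. We use induction on the integer part of $e/\varepsilon_0$, where $e=\lim E(u_k)$. The case $e<\varepsilon_0$ has just been treated.

If $e\ge\varepsilon_0$, we use Hersch's lemma [H]: a nonzero finite measure without atoms on the round sphere can be moved by a Möbius transformation so that its center of mass is the origin. Apply it to each energy density. Since rotations preserve this condition, we may use maps $z\mapsto a_k+b_kz$. Every atom of the limit then has mass at most $e/2$. If no atom has mass at least $\varepsilon_0$, we are done. Otherwise Lemma 3.3 gives two sequences on $\mathbf S^2$, each with limiting energy at most $e-\varepsilon_0$. They inherit any index bound, and their measures $\mathbf m$ and their areas add up to those of $u_k$, up to $o(1)$. This completes the induction.

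On a general $\Sigma$, remove the finitely many atoms of mass at least $\varepsilon_0$ by Lemma 3.3. This does not change the weak limit. The two cases above apply to the resulting sequences and give (0.1), the area identity and the assertion on the support of $\nu$. Taking total masses gives the formula for the energy.

Finally, each spherical sequence agrees with a rescaling of $u_k$ outside finitely many round disks of energy $o(1)$. If its harmonic limit is nonconstant, unique continuation forces these disks to shrink to points. So each $\omega_i$ is a weak limit of rescalings of $u_k$. ∎

## 4. Approximation by maps of trees

This section is devoted to Theorem 3.1. We begin with a linear statement.

**Lemma 4.1.** *Let $\psi\in W^{1,2}_0(D,\mathbf R^L)$ satisfy $|\Delta\psi|(D)\le\delta$, where $\delta>0$. Then there are Lipschitz maps $s:D\to\mathbf R$ and $S:D\to\mathbf R^L$ that vanish on $\partial D$ and satisfy $|S|\le1$, $\|\nabla s\|_2\le\|\nabla\psi\|_2$, and*
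$$\int_D|\nabla\psi-S\otimes\nabla s|^2+|\nabla S|^2+(1-|S|)^2|\nabla s|^2\le C(\delta+\delta^2).$$

*Proof.* The Dirichlet heat semigroup is strongly continuous on $W^{1,2}_0$, and it increases neither $\|\nabla\psi\|_2$ nor $|\Delta\psi|(D)$. So we may assume that $f=-\Delta\psi$ is smooth on $\overline D$.

Choose a smooth function $\sigma>|f|$ on $\overline D$ with $\int\sigma<2\delta$, and solve $-\Delta h=\sigma$ with $h=0$ on $\partial D$. By Hopf's lemma, $\nabla h\ne0$ on $\partial D$. After a small compactly supported perturbation of $h$, with the corresponding change of $\sigma$, we may assume that $h$ is a Morse function.

*Step 1: the tree.* Consider the pairs $x=(t,U_x)$, where $t\ge0$ and $U_x$ is a component of $\{h\ge t\}$. They form a finite tree $\mathcal T$ with root $(0,\overline D)$. We use $t$ as the length parameter on its edges.

Send $z\in\overline D$ to the pair at height $h(z)$ whose component contains $z$. This map is Lipschitz, and we use it to regard functions on $\mathcal T$ as functions on $D$. Put
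$$M(x)=\int_{U_x}\sigma,\qquad F(x)=\int_{U_x}f,$$
so that $|F|\le M$. At regular heights, the divergence theorem gives
$$M(x)=\int_{\partial U_x}|\nabla h|,\qquad F(x)=\int_{\partial U_x}\frac{\nabla\psi\cdot\nabla h}{|\nabla h|} .$$
Let $\varphi:\mathcal T\to\mathbf R^L$ be Lipschitz and vanish at the root. By the coarea formula,
$$\int_D|\nabla\varphi|^2=\int_{\mathcal T}M|\varphi'|^2dt,\qquad\int_D\nabla\psi\cdot\nabla\varphi=\int_{\mathcal T}F\cdot\varphi'\,dt .$$
Define $\bar\psi$ on $\mathcal T$ by $\bar\psi'=F/M$, with value $0$ at the root. Then, for all such $\varphi$,
$$\int_D\nabla\bar\psi\cdot\nabla\varphi=\int_D\nabla\psi\cdot\nabla\varphi=\int_Df\cdot\varphi .\tag{4.1}$$
In particular $\|\nabla(\psi-\bar\psi)\|_2^2=\|\nabla\psi\|_2^2-\|\nabla\bar\psi\|_2^2$.

*Step 2: $\bar\psi$ is close to $\psi$.* Define
$$G_{\mathcal T}(a,b)=\int_{\{x\,:\,a,b\in U_x\}}\frac{dt}{M(x)},\qquad K=G-G_{\mathcal T}.$$
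We claim that
$$K\ge-c_0,\qquad c_0=\frac{\log4}{2\pi}.\tag{4.2}$$
Let $x$ be a point of positive height with $a,b\in U_x$ and $a\ne b$. Let $J$ be the integral of $1/M$ along the path from the root to $x$. Consider the function on $\mathcal T$ that vanishes at the root, has derivative $1/M$ along this path, and has derivative $0$ elsewhere. It equals $J$ on $U_x$, and its Dirichlet integral is $J$. So $U_x$ has capacity at most $1/J$ in $D$.

On the other hand, by Grötzsch's theorem a continuum in $D$ containing $0$ and $r\in(0,1)$ has capacity at least $2\pi/\log(4/r)$; see [LV, Chapter II]. After an automorphism of $D$ this gives $J\le G(a,b)+c_0$. Taking the supremum over $x$ proves (4.2).

By Fubini's theorem, $\|\nabla\bar\psi\|_2^2=\iint G_{\mathcal T}(a,b)\,f(a)\cdot f(b)$. Hence
$$\|\nabla(\psi-\bar\psi)\|_2^2=\iint K(a,b)\,f(a)\cdot f(b).$$
The same computation with $\sigma$ in place of $f$ gives $\iint K\,\sigma\sigma=0$, because $h$ is already a function on $\mathcal T$. Since $K+c_0\ge0$ and $|f|\le\sigma$, we obtain
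$$\|\nabla(\psi-\bar\psi)\|_2^2\le\iint(K+c_0)\,f(a)\cdot f(b)\le\iint(K+c_0)\,\sigma(a)\sigma(b)\le4c_0\delta^2 .\tag{4.3}$$

*Step 3: the direction changes slowly.* Define $s$ on $\mathcal T$ by $s'=|\bar\psi'|$, with value $0$ at the root. Then $\|\nabla s\|_2=\|\nabla\bar\psi\|_2\le\|\nabla\psi\|_2$.

For $x\in\mathcal T$, let $c_x:[0,s(x)]\to\mathbf R^L$ be the arclength parametrization of $\bar\psi$ along the path from the root to $x$. Extend it by zero to negative parameters. For $0\le r\le1$ set
$$S_r(x)=c_x(s(x))-c_x(s(x)-r),\qquad\theta_r(x)=c_x'(s(x)-r).$$
The map $S_r$ is Lipschitz, vanishes at the root, and satisfies $|S_r|\le1$. Almost everywhere on $\{s'\neq0\}$ we have $|\theta_0|=1$ and $|\theta_r|\le1$. Moreover,
$$\nabla\bar\psi=\theta_0\otimes\nabla s,\qquad\nabla S_r=(\theta_0-\theta_r)\otimes\nabla s .$$
Taking $\varphi=S_r$ in (4.1) gives
$$\int|\theta_0-\theta_r|^2|\nabla s|^2\le2\int\theta_0\cdot(\theta_0-\theta_r)|\nabla s|^2=2\int f\cdot S_r\le2\delta .$$
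Put $S=S_1=\int_0^1\theta_r\,dr$. The case $r=1$ gives $\int|\nabla S|^2\le2\delta$. Jensen's inequality gives $\int|\theta_0-S|^2|\nabla s|^2\le2\delta$. Together with (4.3) and $1-|S|\le|\theta_0-S|$, this proves the lemma. ∎

*Proof of Theorem 3.1.* Take $P$ and $\psi$ from Theorem 2.2, and apply Lemma 4.1 to $\psi$. Put $Z=PS$ and $T=\Pi(u)Z$. By (2.2),
$$\|\nabla w-Z\otimes\nabla s\|_2^2\le C\delta .$$
By (2.4), Lemma 2.3 and (2.1),
$$\int(|S|^2+|w|^2)|\nabla v|^2\le C\delta .\tag{4.4}$$
Since $(1-\Pi(u))\nabla w=(\Pi(u)-\Pi(v))\nabla v$, these two estimates imply
$$\int|Z-T|^2|\nabla s|^2\le C\delta .$$
As $|Z|=|S|\ge|T|$, this bounds every term in the theorem except $|D^uT|^2$. For that term, (1.1) gives
$$D^uT=\Pi(u)\Big(P\nabla S+\big(\nabla P+\Gamma(u)[\nabla w]P\big)S+\Gamma(u)[\nabla v]PS\Big).$$
The three summands are controlled by Lemma 4.1, (2.2) and (4.4), respectively. ∎

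## 5. Compactness of almost critical maps with small energy

Here we prove Theorem 3.2. Let $v_k,s_k,T_k$ be given by Theorem 3.1.

### 5.1. The limit map and the defect

By (2.3) and elliptic regularity, a subsequence of $v_k$ converges smoothly on compact subsets of $D$. By (2.1), its limit is $u_\infty$. So $u_\infty$ is smooth and harmonic.

Write $|\nabla s_k|=|T_k||\nabla s_k|+(1-|T_k|)|\nabla s_k|$. Then Theorem 3.1 yields
$$|\nabla v_k||\nabla s_k|\to0,\qquad|\nabla u_k-T_k\otimes\nabla s_k|\,|\nabla s_k|\to0,\qquad\nabla s_k\to0\quad\text{in }L^1,\tag{5.1}$$
$$|T_k|\,|\nabla u_k-T_k\otimes\nabla s_k|\to0,\qquad\langle\nabla u_k,T_k\rangle-\nabla s_k\to0,\qquad T_k\to0\quad\text{in }L^2.\tag{5.2}$$
The last assertion of (5.1) also uses (2.1). The last assertion of (5.2) follows from $|\nabla|T_k||\le|D^{u_k}T_k|$ and Poincaré's inequality.

Fix $\Lambda>0$. Let $\lambda_k$ be the image of the measure $\frac12\zeta^2|\nabla s_k|^2dz$ under
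$$(T_k,s_k):D\to TN\times\mathbf R/\Lambda\mathbf Z .$$
A subsequence converges weakly to a measure $\lambda$. Since $\int(1-|T_k|)^2|\nabla s_k|^2\to0$, this measure is carried by $SN\times\mathbf R/\Lambda\mathbf Z$. Let $\lambda_0$ be its projection to $SN$, and let $\nu_\zeta$ be the average of $\lambda_0$ and its image under $V\mapsto-V$. By passing to a further subsequence, we can later change $\Lambda$ without changing $\lambda_0$.

Extend $\Phi\in C^\infty(SN)$ to a function $\Phi(y,p)$ on $N\times\mathbf R^L$ that is positively homogeneous of degree two in $p$ and smooth for $p\neq0$. Then
$$|\Phi(y,p+p')-\Phi(y,p)-\Phi(y,p')|\le C|p||p'|,\qquad|\Phi(y,p)-\Phi(y',p)|\le C|y-y'||p|^2.$$
By Theorem 3.1 and (5.1),
$$\int\Phi\,d\mathbf m_\zeta(u_k)=\int\Phi\,d\mathbf m_\zeta(v_k)+\frac14\int\zeta^2\big(\Phi(u_k,T_k)+\Phi(u_k,-T_k)\big)|\nabla s_k|^2+o(1).$$
Hence $\mathbf m_\zeta(u_k)\rightharpoonup\mathbf m_\zeta(u_\infty)+\nu_\zeta$.

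Since $T_k\otimes\nabla s_k$ has rank at most one, the same estimates give
$$\partial_1u_k\wedge\partial_2u_k-\partial_1v_k\wedge\partial_2v_k\to0\quad\text{in }L^1.$$
This proves the convergence of the areas.

### 5.2. The first variation

Let $\mathcal X$ be the generator of the geodesic flow. For a smooth function $H$ on $TN\times\mathbf R/\Lambda\mathbf Z$, put
$$X_k=\zeta^2H(T_k,s_k)\,T_k .$$
The norms $\|X_k\|$ are bounded, so $\int\langle\nabla u_k,D^{u_k}X_k\rangle\to0$. By (5.2) and $\|D^{u_k}T_k\|_2\to0$, it follows that
$$\int\nabla s_k\cdot\nabla\big(\zeta^2H(T_k,s_k)\big)\to0 .$$
The term containing $\nabla\zeta$ tends to zero by (5.1). In terms of the horizontal and vertical derivatives of $H$,
$$\nabla\big(H(T_k,s_k)\big)=d^hH(\nabla u_k)+d^vH(D^{u_k}T_k)+\partial_sH\,\nabla s_k .$$
The vertical term contributes $o(1)$. By (5.1), we may replace $\nabla u_k$ by $T_k\otimes\nabla s_k$ in the horizontal term, and $d^hH(T_k)=\mathcal XH(T_k,s_k)$. Therefore
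$$\int(\mathcal X+\partial_s)H\,d\lambda=0 .$$
So $\lambda$ is invariant under the flow
$$(V,s)\longmapsto(g^tV,s+t).\tag{5.3}$$
In particular $\lambda_0$ is invariant under $g^t$, and $\nu_\zeta\in\mathcal I$.

### 5.3. The second variation

Let $Y$ be a smooth section over $SN\times\mathbf R/\Lambda\mathbf Z$ of the pullback of $TN$, and let $\dot Y$ be its covariant derivative along (5.3). Extend $Y$ smoothly to $TN\times\mathbf R/\Lambda\mathbf Z$ so that it vanishes for $|V|\le\frac12$. Then $Y$ and its first derivatives are bounded by $C|V|$ for $|V|\le1$.

Put $X_k=\zeta\,Y(T_k,s_k)$. The norms $\|X_k\|$ are bounded. By the chain rule and (5.2),
$$D^{u_k}X_k-\zeta\,\dot Y(T_k,s_k)\otimes\nabla s_k\to0\quad\text{in }L^2 .$$
Treating the curvature term by (5.2) as well, we obtain
$$Q_{u_k}(X_k)\to q(Y):=2\int|\dot Y|^2-\langle\mathrm{Rm}(Y,V)V,Y\rangle\,d\lambda.\tag{5.4}$$

Suppose that the sequence has index at most $I$ and that $\lambda_0(SN\setminus\mathcal G)>0$. Let $O_{j,\ell}$ be the open set of $V\in SN$ whose geodesic has Morse index at least $j$ on $[0,\ell]$, with fixed endpoints.

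The sets $g^a(O_{1,\ell})$ with $a\in\mathbf Z$ and $\ell\in\mathbf N$ cover $SN\setminus\mathcal G$. So $\lambda_0(O_{1,\ell_1})>0$ for some $\ell_1$. By Poincaré recurrence, almost every vector in this set returns to it infinitely often under $g^{\ell_1}$. Its geodesic then contains infinitely many non-overlapping segments of positive index. Hence $\lambda_0(O_{I+1,\ell})>0$ for some $\ell\in\mathbf N$.

Now take $\Lambda=\ell+1$, and choose $(V_0,s_0)\in\operatorname{supp}\lambda$ with $V_0\in O_{I+1,\ell}$. The map
$$(V,t)\mapsto(g^tV,s_0+t)$$
embeds $SN\times(-\frac12,\ell)$ as a flow box. By invariance, $\lambda=\lambda'\otimes dt$ in this box, with $V_0\in\operatorname{supp}\lambda'$.

For $V$ near $V_0$, choose fields $Y_0^V,\dots,Y_I^V$ along the geodesic of $V$, depending smoothly on $V$ and supported in a fixed compact subset of $(0,\ell)$, such that the index form is negative definite on their span. Let $\chi$ be a cutoff supported near $V_0$ with $\chi(V_0)=1$. Define
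$$Y_j(g^tV,s_0+t)=\chi(V)\,Y^V_j(t),$$
and extend by zero. Then $q(\sum a_jY_j)$ is a negative definite form in $a\in\mathbf R^{I+1}$.

By (5.4) and the bound on $\|X_k\|$, there is $c>0$ with $\operatorname{ind}_c(u_k)\ge I+1$ for all large $k$. This contradiction shows that $\lambda_0$ is supported in $\mathcal G$. Since $\mathcal G=-\mathcal G$, so is $\nu_\zeta$. This completes the proof of Theorem 3.2. ∎

## 6. Construction of sequences with prescribed defect

We prove the converse assertions of Theorems 0.1 and 0.2. Moving slowly along a long geodesic is a familiar way to lose energy; compare [P].

Let $\nu\in\mathcal I$ and fix $y_0\in N$. By the ergodic decomposition, $\nu$ is a weak limit of finite sums of symmetrizations of measures $e\nu_0$, where $e>0$ and $\nu_0$ is an ergodic probability measure on $\operatorname{supp}\nu$. We realize each summand by maps of a disk that equal $y_0$ near the boundary. Placing these in disjoint small conformal disks of $\Sigma$ and taking a diagonal sequence then realizes $\nu$.

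**The maps.** By Birkhoff's theorem, there is a geodesic $\gamma$ with $\gamma'(0)\in\operatorname{supp}\nu$ whose forward orbit equidistributes to $\nu_0$. Let $c:[0,\infty)\to N$ be a smooth curve with $c(0)=y_0$ and $c=\gamma$ on $[1,\infty)$.

Let $\eta$ be a smooth function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, with $\eta'>0$ on $(0,1)$. Put $a=\frac\pi e\int\eta'^2$. In the coordinates $z=\exp(-t+i\theta)$ on $D_2(0)$, set
$$f(t)=\ell\,\eta\Big(\frac t{a\ell^2}\Big),\qquad u_\ell=c\circ f .$$
This map is smooth, and it equals $y_0$ for $|z|\ge1$. As $\ell\to\infty$,
$$\int|f''|\,dt=O(\ell^{-1}),\qquad\int_{\{f\le1\}}f'^2\,dt\le\sup_{\{f\le1\}}f'=o(\ell^{-1}).\tag{6.1}$$
For an even function $\Phi\in C^0(SN)$, equidistribution gives
$$\int\Phi\,d\mathbf m(u_\ell)=\frac\pi a\int_0^1\Phi(\gamma'(\ell r))\,\eta'(\eta^{-1}(r))\,dr+o(1)\longrightarrow e\int\Phi\,d\nu_0 .$$
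So $\mathbf m(u_\ell)$ converges to the symmetrization of $e\nu_0$. The diagonal sequence converges weakly to $y_0$. Its maps have zero area, so the area identity shows that it has no bubbles.

**The tension.** With respect to $dt\,d\theta$,
$$\tau(u_\ell)=f''\,c'(f)+f'^2\,(\nabla_{c'}c')(f),$$
which tends to zero in $L^1$ by (6.1).

Let $J(t)=\int_t^\infty\tau(u_\ell)$. The second term contributes $o(\ell^{-1})$ to $J$. The first contributes
$$\frac1{a\ell}\int_{t/(a\ell^2)}^1\eta''(r)\,c'(\ell\eta(r))\,dr .$$
This integral tends to zero uniformly in $t$. Indeed, on compact subintervals of $(0,1)$ we can integrate by parts, since $c$ is bounded, and near the endpoints the integrand is bounded. Thus $\sup|J|=o(\ell^{-1})$.

If $\bar\varphi(t)$ is the circular mean of a test function $\varphi$, then
$$|\langle\tau(u_\ell),\varphi\rangle|=2\pi\Big|J(0)\cdot\bar\varphi(0)+\int_0^{a\ell^2}J\cdot\bar\varphi'\,dt\Big|\le C(1+\sqrt a\,\ell)\sup|J|\,\|\varphi\|_{W^{1,2}} .$$
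So $\tau(u_\ell)\to0$ in $H^{-1}$. This finishes the proof of Theorem 0.1.

**The index.** Suppose that $\nu$ is supported in $\mathcal G$, and write $K=\mathrm{Rm}(\cdot,c')c'$. Along a complete geodesic without conjugate points in a closed manifold, the Riccati equation $U'+U^2+K=0$ has a bounded symmetric solution [G, E]. Take such a solution along $\gamma|_{[1,\infty)}$, and extend it to a smooth symmetric field along $c$.

Integrating the divergence of $\langle UX,X\rangle\nabla f$ gives
$$Q_{u_\ell}(X)=\int|D^{u_\ell}X-UX\otimes\nabla f|^2-\int\langle(U'+U^2+K)X,X\rangle|\nabla f|^2-\int\langle UX,X\rangle\Delta f .$$
By (6.1), $Q_{u_\ell}(X)\ge-o(1)\|X\|_\infty^2$. So the diagonal sequence can be chosen to have index zero.

Finally, if $\mathcal G$ is nonempty, it carries a nonzero element of $\mathcal I$ by the Krylov–Bogolyubov theorem. This gives the last assertion of Theorem 0.2. ∎

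## 7. Appendix

**Lemma 7.1.** *Let $p,f,g\in W^{1,2}(D)$, with $p$ bounded, and suppose that one of the three has zero trace. Then*
$$\Big|\int_Dp\,df\wedge dg\Big|\le C\|\nabla p\|_{2,\infty}\|\nabla f\|_2\|\nabla g\|_2 .$$

*Proof.* Extend the function with zero trace by zero. Extend each of the other two by reflecting it across $\partial D$ and cutting it off to its mean value outside $D_2(0)$. This increases the relevant norms of the gradients by at most a constant factor, and the integral becomes an integral over the plane.

By [CLMS], $df\wedge dg$ lies in the Hardy space $\mathcal H^1(\mathbf R^2)$, with norm at most $C\|\nabla f\|_2\|\nabla g\|_2$. Poincaré's inequality gives $\|p\|_{BMO}\le C\|\nabla p\|_{2,\infty}$. The lemma follows from $\mathcal H^1$–$BMO$ duality. ∎

**Lemma 7.2.** *Let $\alpha\in W^{1,2}_0(D,\mathbf R^L)$ satisfy $|\int\nabla\alpha\cdot\nabla\varphi|\le\kappa\|\varphi\|$ for all $\varphi\in C_c^\infty(D,\mathbf R^L)$. Then there is $\psi\in W^{1,2}_0(D,\mathbf R^L)$ with*
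$$|\Delta\psi|(D)+\|\nabla\psi\|_{2,\infty}+\|\nabla(\alpha-\psi)\|_2\le C\kappa .$$

*Proof.* Embed the test functions in $C_0(D)\times L^2(D)$ by $\varphi\mapsto(\varphi,\nabla\varphi)$. The Hahn–Banach theorem gives $-\Delta\alpha=\mu+\operatorname{div}F$ with $|\mu|(D)\le\kappa$ and $\|F\|_2\le\kappa$.

Let $\psi$ be $\alpha$ minus the solution in $W_0^{1,2}$ of $-\Delta\alpha'=\operatorname{div}F$. Then $\|\nabla(\alpha-\psi)\|_2\le\kappa$, and $\psi$ is the Green potential of $\mu$. The weak-$L^2$ bound follows from $|\nabla_zG(z,a)|\le C/|z-a|$. ∎
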